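\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\br}{\bar r}

\newtheorem*{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{Liouville theory for Hurwitz coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random simply ramified coverings of $\PP^1$ by a rational
curve and prove that, as the degree grows, their sheets become
distributed on the covering curve according to the Liouville measure
of pure two-dimensional gravity.
\end{abstract}

\section{Introduction}

\subsection{}

In \cite{Z}, D.~Zvonkine proposed random ramified coverings of $\PP^1$
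as a model of two-dimensional gravity. Its partition function is the
generating function of Hurwitz numbers, which is a Toda $\tau$-function
by a theorem of A.~Okounkov \cite{O}. Zvonkine showed that in large
degree it reproduces the numbers given by matrix models and by
intersection theory on the moduli of curves.

Two-dimensional gravity has a third description, the Liouville field
theory \cite{KPZ,Da,DK}. It predicts the surface itself, that is, the
law of its area in a conformal coordinate. A covering is a Riemann
surface, so this is a precise prediction about Hurwitz theory. We prove
it in genus zero.

\subsection{}\label{model}

Fix a probability measure on $\PP^1$ with bounded logarithmic
potential, for instance the round area. Set $q=e^{-1-1/N}$ and choose a
degree $d$ with probability proportional to
$$
d(d-1)(d-2)\,\frac{H_d}{(2d-2)!}\,q^d\,,\qquad
H_d=(2d-2)!\,\frac{d^{d-3}}{d!}\,.
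$$
Choose $2d-2$ independent points from the fixed measure, one of the
$H_d$ coverings $f$ of genus zero simply ramified over them, and three
distinct poles $x_1,x_2,x_3$ of $f$. The last two choices are uniform.
In the coordinate in which these poles are $0,1,\infty$ we obtain a
random measure
$$
\mu=\frac1N\sum_{f(x)=\infty}\delta_x\,.
$$

Let $|z,w|$ be the chordal distance on the unit sphere and let
$G(z,w)=-\log|z,w|+\mathrm{const}$ have mean zero. Denote by $\cG_\ga$
the law of the Gaussian field $X$ with covariance $\ga^2G$ and mean
$\ga^2\sum_{j\le3}G(x_j,\cdot)$. For $\ga^2=8/3$ form the
multiplicative chaos
$$
\cM=\lim_{\epsilon\to0}\epsilon^{4/3}\,e^{X_\epsilon}\,dA\,,
$$
where $X_\epsilon$ is the circle average \cite{DS}. Weight $\cG_\ga$ by
$|\cM|^{-1/2}$, where $|\cM|$ is the total mass, and multiply
$\cM/|\cM|$ by an independent Gamma variable of shape $1/2$. The result
is the \emph{Liouville measure} of \cite{DKRV}. Up to its total mass it
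is the quantum sphere of \cite{DMS}, see \cite{AHS}.

We prove that \emph{$\mu$ converges in law to the Liouville measure as
$N\to\infty$.}

\subsection{}

The lowest Toda equation concerns the addition of one sheet to a
covering. We use a local form of this operation. Removing sheets one at
a time, we find that a ramification point can be traded for two poles
by a surgery in a small region. The new piece can be glued in with an
arbitrary twist, and the conformal structure is holomorphic in the
twist, so on average the surgery does not distort the rest of the
curve. Summing over all locations gives the integration by parts
formula of Liouville theory for the field $\log|df|$, with an unknown
random variance $V$.

The dispersionless Toda equations show that $V$ has mean at most
$6/25$. The symmetry among the poles forces $V\ge6/25$, with equality
only for the Liouville measure.

\subsection{}

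For planar maps, convergence under a conformal embedding was
conjectured in \cite{DS,DKRV}. It has been proved for mated-CRT maps
\cite{GMS}, for triangulations in the Cardy embedding \cite{HS}, and
recently, under Riemann uniformization, for tree-weighted and
Fortuin--Kasteleyn maps \cite{HY,OA}. We know of no such result in the
literature for Hurwitz coverings. Our proof does not depend on these
works, and it uses neither SLE nor an encoding by random walks.

Several ideas are borrowed. The role of Weyl invariance comes from
\cite{Da,DK}. Removing a sheet is the Jucys--Murphy decomposition, used
for coverings in \cite{CD}, and iterating it is a peeling process in the
sense of \cite{An}. Peeling was applied to conformal structures in
\cite{Cu}, and gluing with a uniform twist appears in \cite{MS}. The
factor \eqref{pants} is Mandelstam's \cite{Ma}, and the parametrization
in Section \ref{burg} solves the string equations studied in \cite{Ta}.

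\subsection{}

As in \cite{Z,DKRV}, the degree is random. We do not prove the
statement for a fixed degree, and we do not treat higher genus.

\section{Two computations}

\subsection{}

We use Hurwitz's formula \cite{GJ}. The weighted number of genus zero
coverings with labelled poles of orders $m_1,\dots,m_k$ and $b=d+k-2$
given simple branch points is $b!\,d^{k-3}\prod m_i^{m_i}/m_i!$.

Mark four poles and fix all branch points except one, $v$. The
coverings form a curve, and the cross-ratio $\la$ of the marks is a
rational function on it. When $v$ meets a fixed branch point $v_j$ and
the covering breaks in two, the local model is $z+(v-v_j)^2/16z$. So
$\la$ has at most
$$
(2d-3)\sum_k\binom{2d-4}{2k-2}k^3(d-k)^3H_kH_{d-k}
$$
zeros of this kind, all double. Its other zeros are simple. They occur
when $v=\infty$ and two marks merge, and there are $O(d^2H_d)$ of them.
By Stirling's formula,
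\begin{equation}\label{deg}
\deg\la\le C\,d^{-3/2}\cdot d^4H_d\,.
\end{equation}

Now mark $n$ poles and average a smooth function of $x_4,\dots,x_n$
over all coverings with given branch points. By \eqref{deg}, the
Laplacian of this average in one branch point has mass $O(d^{-3/2})$.
Two probability measures with bounded potentials differ by the
Laplacian of a bounded function. Changing the law of the branch points
one at a time therefore changes the moments of $\mu/|\mu|$ by
$O(d^{-1/2})$.

\emph{From now on the branch points are uniform on the unit circle.}

\subsection{}

At a pole or zero $x$ write $f^{\pm1}\sim(a/(z-x))^m$. For two such
points,
$$
|u(x,x')|=\frac{|aa'|}{|x-x'|^2}
$$
does not depend on the coordinate. The points are the centers of
disjoint conformal discs of radii $|a|$ and $|a'|$, so $|u|\le1$. Let
$c_d$ be the mean of $\log|u|$ for two distinct poles or, equivalently,
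two distinct zeros.

The product of $u$ over all marked coverings is a symmetric invertible
function of distinct branch points, so it is a constant times a power
of $\prod(v_i-v_j)$. On the circle $\log|v_i-v_j|$ has mean zero. Hence
$c_d$ is the constant term of the average of $\log|u|$ in the limit
$|v_1|\ll|v_2|\ll\cdots$.

In this limit the coverings are described by trivalent trees with
ordered vertices and weighted edges. A tree is counted with the product
of its inner weights \cite{CJM}. A vertex carries the map
$\mathrm{const}\cdot z^a(z-1)^c$, where $a+b+c=0$ are the signed weights
of its edges. For critical value $1$, this map has
\begin{equation}\label{pants}
\log|u(0,\infty)|=\Big(\frac1a+\frac1b\Big)
\big(a\log|a|+b\log|b|+c\log|c|\big)\,.
\end{equation}
Other critical values add a multiple of $\log|v|$. Since $u$ is
multiplicative across a node, the constant term is the sum of
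\eqref{pants} along the path joining the two marked leaves.

\subsection{}\label{burg}

Place the vertices at times in $[0,1]$ and give weights $p$ and $p'$ to
zeros and poles. Let $y_a(t)$ count the subtrees attached at time $t$
by an edge of signed weight $a$, including the factor $|a|$. Then
$y=\sum_{a\ne0}y_ax^a$ satisfies the genus zero cut-and-join equation
$$
\partial_ty=y\,Dy\,,\qquad D=x\partial_x\,.
$$
Its positive part at $t=0$ is $px$ and its negative part at $t=1$ is
$p'/x$. These conditions determine it as a series in $p,p'$, and one
checks that
$$
y=z+T+\frac Tz\,,\qquad px=z\,e^{-t(z+T)+(1-t)T/z}\,,\qquad
pp'=Te^{-T}\,.
$$
Differentiation gives $p\,\partial_py=Dz$. This counts subtrees with a
marked zero.

Write $z_a=[x^a]z$. Since $1/a+1/b=-c/ab$, the generating function of
$\log|u|$ is
$$
-\int_0^1dt\sum_{a+b+c=0}
\big(a\log|a|+b\log|b|+c\log|c|\big)\,z_az_b\,(Dy)_c\,.
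$$
Terms with a zero index vanish. Writing the coefficients as residues,
we get
$$
-2T\int_0^1dt\sum_{k\ne0}\log|k|\;[z_1^0z_2^0]\,
\Big(\frac{x(z_2)}{x(z_1)}\Big)^k\Big(\frac{z_2^2}{z_1}-z_1\Big)\,.
$$

\subsection{}

Put $z_{1,2}=\sqrt T\,rE^{\pm1}$. Then
$$
\Big(\frac{x(z_2)}{x(z_1)}\Big)^k=E^{-2k}
\exp\Big(k\sqrt T\,(E-E^{-1})\big(tr+(1-t)r^{-1}\big)\Big)\,,
$$
and $\int_0^1[r^{-1}]\,(tr+(1-t)r^{-1})^j\,dt=1/(j+1)$ for odd $j$.
After symmetrizing in $k\mapsto-k$, the coefficient of $T^m$, $m\ge2$,
becomes
$$
-\frac1{m\,(2m-2)!}\sum_{k\ne0}(-1)^{m-k}\binom{2m}{m+k}
k^{2m-2}\log|k|=-\frac4m\,I_m\,,
$$
where $I_m=\int_0^\infty\theta^{1-2m}\sin^{2m}\theta\,d\theta$. The last
equality follows by integrating by parts $2m-2$ times and applying
Frullani's formula. Lagrange inversion now gives
$$
c_d=-\frac{4d}{d-1}\sum_{m=2}^dI_m\prod_{i<m}\Big(1-\frac id\Big)\,.
$$
For example, $c_2=-\log16$. By Laplace's method
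$I_m=3/(2m)+O(m^{-2})$, so
\begin{equation}\label{cd}
c_d=-3\log d+\mathrm{const}+o(1)\,.
\end{equation}

\section{Removing sheets}

\subsection{}

We consider the ensemble of Section \ref{model} with any fixed number
$n\ge3$ of marked poles, and write $\E_n$ or $\E$ for the expectation.
The first three marks are always $0,1,\infty$. The mass $|\mu|=d/N$
tends to a Gamma variable of shape $n-5/2$, and
$\E|\mu|=n-5/2+O(N^{-1/2})$.

Put $M=N^\delta$. The exponents $c,C>0$ below do not depend on
$\delta$, which is fixed at the end to be sufficiently small. A
quantity is \emph{negligible} if it can be made $O(N^{-A})$ for any
prescribed $A$. It is \emph{small} if it is $O(M^CN^{-c})$ times a
fixed power of the number and of the $C^{10}$ norms of the test
functions involved. We write $\approx$ for equality up to a small
error.

\subsection{}

The preimage of the unit circle is a graph whose vertices are the
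ramification points. Its faces are \emph{black} if they contain a pole
and \emph{white} if they contain a zero. The circle has length $1$.

A \emph{disc} of perimeter $\ell$ is a genus zero covering with one
distinguished pole of order $\ell$, the other poles being simple. The
face of that pole is the \emph{cap}. We think of the cap as removed,
and we choose one of the $\ell$ points over $1$ on its boundary. A disc
with $b$ branch points and $j$ other poles has weight $q^j/b!$,
integrated over the branch points. By Hurwitz's formula the total
weight is
$$
W_\ell=\frac{\ell^\ell}{\ell!}\,e^{\ell T}
\Big(\frac1\ell-\frac T{\ell+1}\Big)\,,\qquad q=Te^{-T}\,,\quad
1-T\sim\sqrt{2/N}\,.
$$
With $j$ marks it is $W^j_\ell=q^j\partial_q^jW_\ell$. We have
$\sum e^{-2\ell}W_\ell\le C$ and, for $\ell\le\sqrt N$,
\begin{equation}\label{W}
c\,\ell^{-C}\le\frac{e^{-2\ell}\,W_\ell^j}{N^{(j-3/2)_+}}\le C\ell^C\,,
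\qquad
\frac{W^3_\ell}{W^3_1}=\frac{W^2_\ell}{W^2_1}
\Big(1+O\big(\ell N^{-1/2}\big)\Big)\,.
\end{equation}
The upper bound holds for all $\ell$.

\subsection{}

To \emph{peel} a disc at a boundary point, we reveal the white face at
that point and all black faces adjacent to it. Let the white face have
$k$ vertices, and push their branch points slightly toward $\infty$.
The revealed black faces and the cap then merge into one planar region.
One of its boundary loops bounds the white face. The others bound new
discs, which can be chosen arbitrarily.

The $k$ transpositions all move the sheet of the white face. Multiply
the monodromy at $\infty$ by them in turn. Each time, the cycle through
this sheet either absorbs a fixed point or loses a cycle, and in genus
zero a lost cycle is never touched again. The lengths of the lost
cycles are the new perimeters. So the revealed piece is given by $k$
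ordered angles, of total measure $1/k!$, and a word of length $k$ in
the letters $\uparrow,1,2,\dots$. Any word occurs along which the length
of the cycle stays positive and goes from $\ell$ to $1$.

The total weight of the discs in which the peeled face has $k$ vertices
is therefore at most
\begin{equation}\label{piece}
\frac{e^{2\ell}}{k!}\Big(qe^2+\sum_me^{-2m}W_m\Big)^k
\le e^{2\ell}\,\frac{C^k}{k!}\,.
\end{equation}
The same count applies if some of the new discs carry marks or are left
empty. It also applies if there is a second cap, of perimeter $\ell'$,
which can be absorbed in $\ell'$ ways.

Let $Q(\ell,\ell')$ be the weight of one step in which a new loop of
length $\ell'$ is left empty and the others are filled with unmarked
discs. Then
$$
Q(\ell,\ell\pm1)\ge c\,,\qquad Q(\ell,\ell+k)\le C^k/k!\,.
$$
A mark lies either in a new disc or in the piece, so
$W^1_\ell\ge(QW^1)_\ell+c\,W_{\ell+1}$. Iterating, we find for
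$\ell,\ell'\le\sqrt N$
\begin{equation}\label{green}
\sum_iQ^i(\ell,\ell')\le C(\ell\ell')^C\,e^{2(\ell-\ell')}\,.
\end{equation}

\subsection{}

A \emph{root} $y$ of a marked covering is one of two things. It is a
pole with a point on the boundary of its face, counted by length. Or it
is a vertex with one of its two black corners, counted with weight
$1/2$. We use the same letter for the pole or vertex. Sums over roots
refer to this measure.

Remove the one or two black faces at $y$. What remains is a disc of
perimeter $1$ or $2$ with a boundary point. Peel there, pass to the new
disc that contains at least $n-1$ marks, peel it at the vertex where it
was cut off, and so on. Stop when the perimeter is at least $M$. The
revealed faces form the \emph{skeleton} of $y$. The last disc is its
\emph{outside} $Y$, and the rest of the surface is its \emph{inside}.
If at some step no disc has $n-1$ marks, we say that $y$ \emph{splits}.

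By \eqref{W}, \eqref{piece} and \eqref{green}, starting from $n$ marks,
the loss of one costs a factor $M^CN^{-1}$ and a split costs
$M^CN^{-3/2}$. This holds for any rule of choosing the peeling points.
Hence
\begin{equation}\label{split}
\E\,\#\{y\text{ with a mark inside}\}\le M^C,\qquad
\E\,\#\{y\text{ that split}\}\le M^CN^{-1/2}.
\end{equation}

\subsection{}\label{memory}

Let $\Lambda_1(\ell)$ and $\Lambda_2(\ell)$ be the total weights of the
unmarked insides of perimeter $\ell$ rooted at a pole and at a vertex.
With one mark the weights are $\dot\Lambda_i=q\,\partial_q\Lambda_i$.

\begin{Lemma}\label{Lmem}
There are numbers $\theta\asymp1$ and $\alpha$, independent of $n$, such
that $\Lambda_2-\theta\Lambda_1$ and
$\dot\Lambda_2-\theta\dot\Lambda_1-\alpha\Lambda_1$ are negligible in the
norm $\sum_\ell\ell^Ce^{2\ell}|\cdot|$.
\end{Lemma}

\begin{proof}
Let $h(\ell)$ be the $Q$-weight of the paths from $\ell$ stopped on
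reaching some $\ell'\ge M$, with final weight $e^{2\ell'}$. Since
$Q(\ell,\ell\pm1)\ge c$, neighboring values of $h$ are comparable. So
the Markov chain $Q(\ell,\ell')h(\ell')/h(\ell)$ goes up by $1$ with
probability at least $c$, and up by $k$ with probability at most
$C^k/k!$. By \eqref{green} with $\ell=\ell'$, its mean lifetime is at
most $M^C$.

Take $k=A\log N/\log\log N$. Upward jumps larger than $k$ are
negligible. On first coming within $k$ of a given level, the chain goes
on to hit that level with probability at least $c^k=N^{-o(1)}$. There
are $M/2k$ disjoint opportunities. Hence, up to a negligible event, two
chains started at $1$ and $2$ have a common first passage position, and
can be coupled from there. This proves the first claim.

By \eqref{W} and \eqref{split}, the norm of $\Lambda_1$ is at least
$M^{-C}$. The first two $q$-derivatives of $\Lambda_i$ have norm at most
$N^C$. The second claim follows by taking the difference quotient of
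the first with step $N^{-A}$, and $\alpha$ is the difference quotient
of $\theta$.
\end{proof}

The same argument shows that the $Q$-paths from $1$, stopped at their
first visit to a given $\ell\le2M$, have weight at least
$M^{-C}e^{-2\ell}$.

\subsection{}

Give a root the \emph{charge} $\omega_y$, equal to $1$ at a vertex,
$-\theta$ at an unmarked pole, and $-\theta-\alpha$ at a mark. Let $s$
be the sign of $\omega_y$ and define
$$
\EE[\,\cdot\,]=\E\sum_{y\text{ not split}}|\omega_y|\,(\,\cdot\,)\,.
$$
For a given perimeter and distribution of marks, this is a product
measure on insides and outsides. So Lemma \ref{Lmem} says that
\begin{equation}\label{neutral}
\EE\,\big|\,\EE[s\,|\,Y]\,\big|\quad\text{is negligible.}
\end{equation}

In particular, by \eqref{split}, the mean of the total charge
$2d-2-\theta d-n\alpha$ is $(1+|\alpha|)$ times a small number. Taking
$n=3$ and $n=4$ we find $(2-\theta)N\approx\alpha\approx-4/5$. Let $K$
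be the divisor of $df$, viewed as a measure of total mass $-2$. Then
\begin{equation}\label{charges}
\sum_y\omega_y\,\delta_y\approx K+\tfrac45\,m\,,\qquad
m=\sum_{j\le n}\delta_{x_j}-\mu\,.
\end{equation}

\subsection{}

Call a covering \emph{regular} if it has the following properties.
\begin{itemize}
\item $d\le MN$, and the branch points are $\ve=N^{-A}$ apart.
\item Each face has at most $\log N$ vertices.
\item Each skeleton has at most $M^C$ faces.
\item Each black face lies in the skeletons of at most $M^C$ roots.
\end{itemize}

\begin{Lemma}
Irregular coverings have negligible probability.
\end{Lemma}

\begin{proof}
The first property is clear. The second follows from \eqref{piece} and
the symmetry $f\mapsto1/f$. The third follows from \eqref{green} and
the Markov property.

For the fourth, suppose that a connected region of $O(M^C)$ faces has
been revealed. We claim that the conditional mean number of roots whose
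skeletons meet it is $O(M^C)$. Consider a root in one of the remaining
discs. Until it reaches the region, its exploration is a $Q$-path, with
at most one step that loses a mark. The step that reaches the region
absorbs a second cap. So the claim follows from \eqref{W},
\eqref{piece} and \eqref{green}.

After that step the complement again consists of independent discs, and
the rest of the skeleton is revealed by peeling them. Start from one
black face and repeat this $k$ times, keeping only coverings with the
first three properties. The $k$th moment of the number of skeletons
through the face is then $O_k(M^{Ck})$, for every $k$.
\end{proof}

All quantities below have moments bounded by powers of $N$. We may
therefore estimate them on regular coverings only.

\section{Conformal estimates}

\subsection{}

Distances and derivatives on the covering curve are spherical. A
\emph{chart} is a univalent map of the unit disc that omits two of
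$0,1,\infty$. Its \emph{size} is the modulus of its derivative at $0$,
and its \emph{core} is the image of a fixed smaller disc. By Koebe's
theorems \cite{Po}, a core of size $a$ has diameter $\asymp a$, area
$\asymp a^2$, and distance at least $ca$ from any omitted point. Charts
in which $f$ has comparable scales and whose cores overlap have
comparable sizes.

Each face is a chart. At a vertex we use the chart $f=v+\ve w^2/2$. At
a point of an edge we use $f^{-1}$ on the disc whose radius is a
quarter of the distance to the nearer end. Each edge is covered by
$O(\log N)$ cores, with bounded overlap.

Let $r_y$ be the diameter of the inside of $y$. The inside contains at
most one mark, so $r_y$ is comparable to the diameter of its boundary.
The boundary is covered by $M^C$ cores, each of which serves at most
$M^C$ roots. Comparing areas, we get for every disc $B$ of radius
$\rho$
\begin{equation}\label{pack}
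\sum_{y\in B,\ r_y\le\rho}r_y^2\le M^C\rho^2\,.
\end{equation}

Put $\phi=\log|df|$. If $B$ contains two points of $K$, then
\begin{equation}\label{L1}
\int_B|\phi+\log\rho|\,dA\le C\rho^2\log N\,.
\end{equation}
Indeed, off the cores of the vertices and the black faces we have
$\rho|df|\ge c\,\ve$ by Koebe's theorem, and $\int|df|^2\le Cd$. Those
of these cores that meet $B$ have sizes $a\le C\rho$ with
$\sum a^2\le C\rho^2$. On them $|df|$ is comparable to $\ve|w|/a$ or to
$1/(a|w|^2)$. Jensen's inequality gives \eqref{L1}.

Chains of charts also show the following. For any genus zero covering
of degree $d$, with zeros and poles of any orders and with $\ve$-separated
branch points on the circle,
\begin{equation}\label{crude}
-\log|u(x,x')|\le Cd^C\log(2/\ve)\,.
\end{equation}

\subsection{}

Let $\br$ be the largest diameter of an edge, so that
$r_y\le M^C\br$.

\begin{Lemma}\label{Lsmall}
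$\E\,\br$ is small.
\end{Lemma}

\begin{proof}
Fix $d$, which we may take larger than $\sqrt N$. Let $\la$ be a fourth
random pole and $L=d^{1/8}$. Since $\la^2$ is a ratio of products of
$u$'s, \eqref{cd} shows that $|\log|\la||\le L$ outside an event of
probability $O(L^{-1}\log d)$. We assume $|\la-1|\ge1/2$. Otherwise the
same argument applies to $\la-1$.

Let $p$ be a point of an edge, with chart of size $a(p)$. Attach a new
sheet along a slit in this chart from $f(p)$ to a nearby $v$. This is a
Schiffer variation, and the coefficient of $(v-f(p))^2$ in $\log\la$ is
a nonzero constant times
$$
\frac{\la-1}{p\,(p-1)(p-\la)\,f'(p)^2}\,.
$$
Let $v$ range over a fixed small fraction of the chart. Then $\log\la$
moves by at most $1$ and sweeps an area at least $c\,a(p)^4$.

These families are discs in the curve of \eqref{deg} for degree $d+1$.
They are disjoint, because $p$ is the ramification point nearest to the
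moving one. There are $2d-1$ choices for the fixed branch point $f(p)$,
and $H_{d+1}\asymp d^2H_d$. Averaging over the fixed branch points, we
see that $\int a(p)^4$ over the graph has mean $O(Ld^{-1/2})$ on the
event considered. So, outside an event of probability $d^{-c}$, all
edge charts of radius at least $c\eta$ have size $O(d^{-1/32})$, where
$\eta=d^{-1/8}$.

It remains to treat the neighborhoods of the vertices. Take
$O(1/\eta)$ discs of radius $\eta$, centered on the circle, whose
concentric quarters cover it. By Hurwitz moves, any $10$ of the
transpositions have the same joint law as the first $10$. By Hurwitz's
formula they form a tree with probability $O(d^{-9})$. So, outside an
event of probability $O(d\eta^9)$, every component over each of our
discs has degree at most $10$.

Shrink the disc so that its boundary stays at distance $c\eta$ from the
branch points of a given component. Each resulting boundary curve is
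covered by a bounded chain of charts, which includes an edge chart of
radius at least $c\eta$. So it has diameter $O(d^{-1/32})$. The region
it bounds is equally small, provided that one of its complementary
components contains two of $0,1,\infty$. If none does, peeling the at
most $10$ white faces of the region produces a split of these three
marks. By the estimate preceding \eqref{split}, summed over the discs,
this has probability at most $M^CN^{1/8-1/2}$.
\end{proof}

\subsection{}\label{twist}

Fix a root $y$ that does not split. Put $r=r_y$, and let $R_0$ be the
larger of $r$ and the distance from $y$ to the marks. Replace the inside
by any other planar piece with the same mark, if there is one. Apply the
area theorem, and then the M\"obius map that restores $0,1,\infty$. A
point at distance $R\ge Cr$ from $y$ moves by at most
\begin{equation}\label{move}
C\beta\,,\qquad\beta=\frac{r^2}R+\frac{r^2}{R_0}\,,
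\end{equation}
and all other points stay within $Cr$ of $y$.

One such replacement multiplies $f$ on the inside by $\zeta^{-\ell}$,
where $\ell$ is the perimeter and $0<|\zeta|\le1$. This inserts a
twisted flat cylinder along the boundary. The positions of all points
are holomorphic in $\zeta$. At $\zeta=0$ we get $Y$ with its cap, and the
inside collapses to the pole $y_0$ of the cap. Since our exploration
commutes with rotations of the circle, the twists with $|\zeta|=1$
preserve $\EE$. We obtain the \emph{mean value property}: the average
over these twists of a holomorphic function of the positions depends on
$Y$ only.

Jensen's formula gives a similar statement for $\log|u(x,x')|$. If $x$
and $x'$ are on the same side, its average is its value on that side,
capped. Otherwise $u$ vanishes to first order at $\zeta=0$, and the
average is the sum, over the two sides, of $\log|u|$ between the point
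and the center of the cap.

\subsection{}\label{field}

Let $(S,y)$ be a rooted covering and let $(S',y')$ be a conditionally
independent copy of it given $Y$, under $\EE$. Put
$$
\sigma_y=\tfrac14\,\EE\big[\,s\,|y,y'|^2\;\big|\;Y\,\big]=O(r^2)\,,
$$
and $\sigma_y=0$ if $y$ splits. In a coordinate centered at $y_0$, both
$y$ and $y^2$ have twist average zero. Taylor's formula gives, for
smooth $g$,
\begin{equation}\label{taylor}
\EE\big[\,s\,g(y)-\sigma_y\,\Delta g(y)\;\big|\;Y\,\big]
=O\big(r^3+|\EE[s\,|\,Y]|\big)\,.
\end{equation}
By \eqref{pack} and Lemma \ref{Lsmall}, $\EE\,r^3$ is small. We correct
the field $\phi$ by setting
$$
\psi(k)=\frac1{2\pi}\int k\phi\,dA-\sum_y|\omega_y|\,\sigma_y\,k(y)\,,
\qquad\Psi(h)=\psi(\Delta h)-2\bar h\,,
$$
where $\bar h$ is the mean of $h$ over the sphere. Without the
correction, $\Psi$ would be $K$.

By \eqref{pack} and \eqref{L1}, $|\psi(k)|\le M^C\sup|k|$. For a
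standard bump function $h$ of radius $\rho$,
\begin{equation}\label{bump}
|\Psi(h)|\le M^C(1+\br/\rho)^2\,.
\end{equation}

The functional $\psi$ depends on $n$ only through the roots counted in
\eqref{split}, so this dependence is small in mean. Suppose next that
the marks stay apart and that we normalize the coordinate by three
other marks. Then $|y,y'|$ is multiplied by the conformal factor, up to
$O(r^2/R_0)$. Hence $\Psi$ is transported as a measure, up to the error
$\sum r^3/R_0$, which is small in mean.

\subsection{}

Let $\psi'$ be the functional $\psi$ of $S'$. The next lemma says that a
surgery changes $\psi$ by a multiple of $\delta_y$.

\begin{Lemma}\label{Lvar}
There are functions $e\ge|t|$ of the pair $(S,S')$ such that:
\begin{enumerate}
\item[\rm(a)] $|\psi(k)-\psi'(k)|\le e\,\|k\|_{C^1}$, and the marks move
by at most $e$;
\item[\rm(b)] $\EE\,e\le M^C$, and $\EE[e(e+\br)]$ is small;
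\item[\rm(c)] $\EE\big[s\,\Gamma(Y)\big(\psi(k)-\psi'(k)-t\,k(y)\big)\big]
\approx0$ whenever $|\Gamma|\le1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $r\ge c$ we take $e=M^C$. Otherwise let $k$ be supported within
distance $\rho$ of $y$, with $|k|+\rho|\nabla k|\le1$. Here either
$\rho\asymp1$ or $\rho\ge M^C\br$.

Consider first $\int k\phi$. Cut $k$ into a piece within distance $Cr$
and pieces at dyadic distances $R\ge Cr$. By \eqref{L1} the first piece
contributes at most $M^Cr^2$. Let $\Phi$ be the map from the outside in
$S$ to the outside in $S'$. A dyadic piece $k_R$ contributes
$$
\int\big(k_R(\Phi)|\Phi'|^2-k_R\big)(\phi+\log R)
-\int k_R(\Phi)|\Phi'|^2\log|\Phi'|\,.
$$
By \eqref{L1} and \eqref{move} this is at most $M^CR\beta$. The total is
at most
$$
e_0=M^C\,r^2R_0^{-1}\log(C/r)\,,
$$
and $\sum_ye_0\le M^C$ by \eqref{pack}.

Now consider the term $\sigma_p\,k(p)$ of a root $p$ at distance $R$
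from $y$. There are three cases.

\emph{Case 1: the skeleton of $p$ shares a face with the inside of $y$,
or $r_p+R\le Cr$.} We bound these terms by $Cr_p^2$, in $S$ and in $S'$
separately. Those with $r_p\le Cr$ sum to at most $M^Cr^2$. For the
others, the skeletons of $p$ and $y$ share a black face, so each $p$
occurs for at most $M^C$ roots $y$.

In the remaining cases $p$ has the same skeleton in $S$ and $S'$. So
$\sigma_p$ is an average over the same insides in both.

\emph{Case 2: $R\ge C(r+r_p)$.} Insert any inside at $p$, and let $D$ be
the displacement of its root caused by the surgery at $y$. We claim
that $D$ depends on the inserted piece by at most $C\beta r_p/R$.

Let $R_p$ be the smaller of $R$ and the distance from $p$ to
$\{0,1,\infty\}$. The displacement is holomorphic and $O(\beta)$ within
distance $R/2$ of $p$, and it vanishes at $0,1,\infty$. Hence
$|D|\le C\beta(R_p+r_p)/R$. This suffices if $R_p\le Cr_p$. Otherwise,
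the insertion is a regluing of the round disc of radius $2r_p$.
Conjugate it by complex dilations of modulus up to $cR_p/r_p$. The same
bound holds throughout this holomorphic family, whose central member is
$S$. The Schwarz lemma proves the claim.

So the term changes by $O(r_p^2\beta/R)$. By \eqref{pack} the sum of
these changes is $O(e_0)$.

\emph{Case 3: $r_p>r$ and $R\le Cr_p$.} If $y$ is inside $p$, then
$\sigma_p$ does not change. Otherwise it changes by at most $Cr_p$ times
the mean of $|D|$ over the insides of $p$. Apply \eqref{move} and
\eqref{pack} to the covering with the new inside. They show that the sum
of $|D|$ over all these $y$ is at most $M^Cr_p$. The motion of $p$
itself is treated in the same way. Each $p$ thus contributes at most
$M^Cr_p^2$ in total.

Let $e$ be a constant times the sum of all these bounds. By
\eqref{pack}, $e\le M^C\br^{1/2}$. The bounds that refer to $S$ sum over
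$y$ to at most $M^C$. The others are handled by exchanging $S$ and $S'$,
whose values of $\br$ agree up to a factor $M^C$. Together with Lemma
\ref{Lsmall}, this proves (a) and (b).

For (c), let $\kappa$ be a sufficiently small negative power of $N$.
Let $\eta$ be a bump of radius $\kappa$ around $y_0$, equal to $1$ on
the concentric half. Put $t=\psi(\eta)-\psi'(\eta)$ if
$\br\le\kappa^2$, and $t=0$ otherwise. By (b) the latter event makes a
small contribution. Write
$$
k=k(y)\,\eta+(k-k(y))\,\eta+k\,(1-\eta)\,.
$$
The second part contributes $O(\kappa e)$.

For the third part, restrict to those $Y$ that have a regular
completion with $\br\le\kappa^2$. Only roots of Case 2 occur, and they
do not depend on the inside of $y$. Expand $\psi(k(1-\eta))$ around the
capped surface, in the displacements of the points, of their
derivatives, and of the inserted roots. The constant term depends on $Y$
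only. The linear terms have twist average zero. By \eqref{move} and the
claim in Case 2, the remainder is at most $M^C\kappa^{-C}r^4/R_0^2$,
whose sum is small in mean.
\end{proof}

\section{The Liouville equation}

\subsection{}

Let $F$ be a smooth function of the marks and of some values
$\psi(k_i)$, with bounded partial derivatives. Denote by $F_i$ its
derivative in $\psi(k_i)$, and put
$$
\Sigma(g)=\Psi(g)+\tfrac45\,m(g)\,.
$$
By \eqref{split} and \eqref{charges},
$$
\E[\Sigma(g)F]\approx\EE\big[(s\,g(y)-\sigma_y\Delta g(y))\,F(S)\big]\,.
$$
By \eqref{neutral} and \eqref{taylor}, the same expression with $F(S')$
is small. Subtract it and expand $F(S)-F(S')$ to first order.

By Lemma \ref{Lvar}(b), the second order terms and the terms with
$\sigma_y$ are small. For the same reason we may replace the
coefficients of the first order terms by their conditional means given
$Y$, and later restore them. The motion of the marks drops out by the
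mean value property. Lemma \ref{Lvar}(c) then gives
\begin{equation}\label{stein}
\E[\Sigma(g)F]\approx\E\sum_iF_i\,\Theta(gk_i)\,,\qquad
\Theta=\sum_y\omega_y\,\EE[\,t\,|\,S,y]\,\delta_y\,.
\end{equation}
The total variation of $\Theta$ has mean at most $M^C$, and its product
with $\br$ has small mean.

\subsection{}

We now show that $\Theta$ acts as a multiple of the area. Apply
\eqref{stein} to $F\,\Psi(h)$, exchange $g$ and $h$, and subtract. Up to
a small error and the norms of the test functions,
$$
\big|\E[F\,\Theta(g\Delta h-h\Delta g)]\big|\le
\E\big[\,|\Psi(h)|\,\nu(|g|)+|\Psi(g)|\,\nu(|h|)\,\big]\,,
\qquad\nu=|\Theta|+|m|\,.
$$
In a conformal coordinate let $h$ be a bump of radius $\kappa$ at $w$,
and let $g=\xi h$, where $\xi$ is the real or imaginary part of $z-w$.
Then
$$
(g\Delta h-h\Delta g)\,dA=-\partial_\xi(h^2)\,d^2z\,.
$$
Integrate against $\kappa^{-2}\varphi(w)\,d^2w$ for a smooth compactly
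supported $\varphi$. By \eqref{bump} the right side becomes
$O(\kappa M^C)$. On the left we get a constant times
$\partial_\xi\varphi\,d^2z$, up to $O(\kappa)$.

Take $\kappa$ to be a sufficiently small negative power of $N$. Any
smooth density of integral zero is a finite sum of such derivatives.
Therefore, with $\vartheta=-\Theta(1)/2$,
\begin{equation}\label{const}
\E[F\,\Theta(k)]\approx-\frac{\E[F\vartheta]}{2\pi}\int k\,dA\,.
\end{equation}
In particular $\Theta(g\Delta h)$ acts as $\vartheta\,(g,h)$, where
$(g,h)=\frac1{2\pi}\int\nabla g\cdot\nabla h\,dA$.

\subsection{}

To compute $\E\vartheta$ we need a test function with a logarithmic
singularity. Write $f\sim a/z$ at $x_1=0$ and put
$$
U=\log|a|=\frac12\log
\left|\frac{u(x_1,x_2)\,u(x_1,x_3)}{u(x_2,x_3)}\right|\,.
$$

\begin{Lemma}\label{Lmean}
The sum of $|U|$ over the roots with a mark inside has mean at most
$M^C$. Its sum over the roots that split has small mean.
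\end{Lemma}

\begin{proof}
Condition on a skeleton of a regular covering and on the distribution
of the marks among its discs. By \eqref{split} it suffices to bound the
conditional mean of $-\log|u(x_i,x_j)|$ by $M^C$. Average over the
twists of all the discs. By Section \ref{twist} we get at most three
terms. One may refer to the capped skeleton, and it is bounded by
\eqref{crude}. The others refer to a capped disc of perimeter
$\ell\le2M$ with $j\ge1$ marks.

Glue such a disc to the insides obtained by exploring from a pole up to
the first visit to $\ell$. By Section \ref{memory} these have weight at
least $M^{-C}e^{-2\ell}$. We get distinct coverings with $j+1$ marks, the
new mark taking the place of the cap. The twist average of $-\log|u|$
can only increase. By \eqref{cd}, its total over all such coverings is
at most $CW^j_1\log N$. Now use \eqref{W}.
\end{proof}

\subsection{}

Let $g_*\le0$ be equal to $\log|z|$ near $0$, smooth elsewhere, and zero
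near $1$ and $\infty$. Let $k_*$ be the smooth part of $\Delta g_*$, so
that $\int k_*\,dA=-2\pi$. We set $g_*(x_1)=U$. By Koebe's theorem,
$|g_*|\le C+|U|$ at all roots.

Call $y$ \emph{large} if the cap of $Y$ has diameter at least a small
constant. The mean number of large roots is small. For a large root,
all charts along the skeleton have size at least $e^{-M^C}$, so
$|g_*(y)|\le M^C$.

Moreover, $g_*(x_4)$ differs by at most $M^C$ between $S$ and $S'$.
Indeed, the boundary of $Y$ avoids a disc of radius $e^{-M^C}$ around
$0$. If this disc contains $x_4$, then it lies outside, and Koebe's
theorem applies to $\Phi$ on it. The same holds with $S$ and $S'$
exchanged.

For a root that is not large, the twist average of $g_*(x_4)$ depends on
$Y$ only, up to $O(r^4/R_0^2)$. By \eqref{neutral}, \eqref{charges} and
Lemma \ref{Lmean},
\begin{equation}\label{scal}
\E_4\big[(\tfrac32-|\mu|)\,g_*(x_4)\big]\approx0\,.
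\end{equation}
Up to a small error, the left side is minus the derivative of
$\E_4\,g_*(x_4)$ in $\log N$. It follows that
\begin{equation}\label{energy}
\E_4\,|g_*(x_4)|\le C\,.
\end{equation}

\subsection{}

Next we sum the charges against $g_*(y)$. By Green's formula, the points
of $K$ other than $x_1$ contribute $U+\frac1{2\pi}\int k_*\phi$, plus a
constant. The charge of $x_1$ is $\approx-6/5$. So the mean of
$\sum\big(\omega_yg_*(y)-|\omega_y|\sigma_yk_*(y)\big)$ is, up to a
constant and a small error,
\begin{equation}\label{logid}
\E_n\Big[\psi(k_*)-\tfrac15\,U-\tfrac45\,\mu(g_*)
+\tfrac45\sum_{j\ge4}g_*(x_j)\Big]\,.
\end{equation}

We compute the same mean by twisting. Split roots and large roots make
small contributions. If $x_1$ is outside, \eqref{taylor} remains valid
with $g_*(y_0)\,\EE[s\,|\,Y]$ added, because $\log|y|$ is harmonic in
$\zeta$. If $x_1$ is inside, Jensen's formula shows that the twist
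average of $g_*(y)$ is a function of $Y$ plus a function $\tau$ of the
inside alone. Both are bounded above.

So only $\EE[s\tau;\ x_1\text{ inside}]$ survives. We may include the
large roots in it, since $|\tau|\le M^C$ for them. By Lemma \ref{Lmean},
$\EE[|\tau|;\ x_1\text{ inside}]\le M^C$. The number $n$ enters only
through the factor $W^{n-1}_\ell/W^{n-1}_1$. By \eqref{W}, the values of
\eqref{logid} for $n=3$ and $n=4$ therefore agree up to a small error.

For functions of three marks, $\E_4[\,\cdot\,]\approx2\,\E_3[\,|\mu|\,\cdot\,]$.
By \eqref{scal}, the last two terms of \eqref{logid} cancel in the
difference. By \eqref{cd},
$$
(\E_3-\E_4)\,U\to-\frac32\Big(\frac{\Gamma'}\Gamma\big(\tfrac12\big)
-\frac{\Gamma'}\Gamma\big(\tfrac32\big)\Big)=3\,,
$$
and so $(\E_3-\E_4)\,\psi(k_*)\to3/5$. Finally,
$\Sigma(1)=\frac45(\frac12-|\mu|)$ for $n=3$. Formulas \eqref{stein} and
\eqref{const} with $g=1$ and $F=\psi(k_*)$ give
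\begin{equation}\label{pin}
\E_3\,\vartheta\approx\tfrac25\,(\E_3-\E_4)\,\psi(k_*)\to\frac6{25}\,.
\end{equation}

\subsection{}

Let $J$ be a sufficiently small positive power of $N$, and choose
$\delta$ so that $M^C/J\to0$. Take disjoint bumps $h_1,\dots,h_J$ of
radius $cJ^{-1/2}$ with $(h_i,h_i)=1$, and put
$$
V=\frac1J\sum_i\Psi(h_i)^2\,.
$$
Let $F$ be a fixed smooth compactly supported function of $V$, of the
marks, and of finitely many values $\Psi(h)$. Apply \eqref{stein} and
\eqref{const} with $g=h_i$ to $F\,\Psi(h_i)$, and average over $i$. Since
$(h,h_i)=O(1/J)$, \eqref{bump} gives
$$
\E[VF]=\E[\vartheta F]+o(1)\,.
$$
The same holds for $F=1$. For a fixed $g$, the terms of \eqref{stein}
that come from the dependence of $F$ on $V$ are $o(1)$. Hence
\begin{equation}\label{steinV}
\E[\Sigma(g)F]=\E[V\,\partial_gF]+o(1)\,,\qquad
\partial_g\Psi(h)=(g,h)\,,\quad\partial_gV=0\,.
\end{equation}

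Taking $F=\Psi(g)$ in \eqref{stein} and using \eqref{pin}, we bound
$\E_3\Psi(g)^2$ by a fixed power of the $C^{10}$ norm of $g$. So
$(V,\Psi,\mu)$ is tight, with $\Psi$ in a Sobolev space of negative
order. Consider the limit along any subsequence. It has four
properties.

\begin{enumerate}
\item[(i)] $\E V\le6/25$, by \eqref{pin} and Fatou's lemma.

\item[(ii)] Let $\Sigma$ be formed with three marks and let
$\delta_g\mu=g\mu$. For smooth cylinder functions of $(V,\Psi,\mu)$,
$$
\E[\Sigma(g)F]=\E\big[V\partial_gF-\tfrac45\,\delta_gF\big]\,.
$$
For $F$ polynomial in $\mu$ this is \eqref{steinV} for all $n$. It
extends because $|\mu|$ has exponential tails. The case $g=1$ shows
that $|\mu|$ is a Gamma variable of shape $1/2$, independent of $V$,
$\Psi$ and $\bar\mu=\mu/|\mu|$.

\item[(iii)] Sample $x_4$ from $\bar\mu$. The law of
$(\Psi,\bar\mu,x_1,\dots,x_4)$ modulo M\"obius maps is symmetric in the
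four points. This follows from Section \ref{field}, since the points
stay apart by \eqref{energy}.

\item[(iv)] The logarithmic energy of $\bar\mu$ and its potentials at
$0,1,\infty$ have finite mean. Indeed, by \eqref{energy} and (iii), the
logarithms of all cross-ratios of sampled points are integrable.
\end{enumerate}

\section{Identification of the limit}

\subsection{}

On the event $V=0$, (ii) gives $\E\,\mu(g)^2\ge\E\,\mu(g^2)$. Summing
over a fine partition $\sum g^2=1$ would produce atoms, which (iv)
excludes. So $V>0$.

Condition on $V$. Define $\ga$, and a field $X$ of mean zero, by
$$
\ga^2=\frac{16}{25V}\,,\qquad\Psi(h)=-\tfrac54V\,(X,h)-2\bar h\,.
$$
Let $D_g$ generate the flow that adds $g$ to $X$ and multiplies
$\bar\mu$ by $e^g$, both up to normalization. Then (ii) reads
\begin{equation}\label{SD}
\E[D_gF]=\E\Big[F\Big(\frac{(X,g)}{\ga^2}+\frac52\,\bar g
-\sum_{j\le3}g(x_j)+\frac12\,\bar\mu(g)\Big)\Big]\,.
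\end{equation}

Without the last term this is the integration by parts formula for
$\cG_\ga$. By (iv), that term is a square integrable vector of the
Cameron--Martin space. So the finite-dimensional marginals of $X$ have
bounded Fisher information relative to $\cG_\ga$. By the logarithmic
Sobolev inequality they have bounded entropy, and $X$ is absolutely
continuous with respect to $\cG_\ga$, compare \cite{BR}.

In particular, $V$ can be read off from the growth of the circle
averages of the potential of $\Psi$, in any coordinate. So (iii) holds
conditionally on $V$. We will prove that $\ga^2>8/3$ is impossible, and
that $\bar\mu=\cM/|\cM|$ when $\ga^2=8/3$. Assume $\ga^2\ge8/3$.

\subsection{}

Pass to the cylinder $z=e^{-t+i\theta}$, on which the field is
$$
X+\tfrac54\,\ga^2\log\frac{|z|}{1+|z|^2}\,.
$$
Let $B_t$ be its circle average, normalized by $B_0=0$. Let $Z$ consist
of the field minus its circle averages, together with the measure
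$\hat\mu=e^{-B_t}\bar\mu$ taken up to a factor. Exchanging $x_2$ and
$x_4$ acts on $Z$ by a translation of the cylinder.

For $g=g(t)$ constant near the ends, $D_g$ preserves $Z$. If $g(0)=0$,
the bracket in \eqref{SD} equals
$$
\ga^{-2}\int g'\,dB+\tfrac14\,g(+\infty)+\tfrac14\,g(-\infty)
+\tfrac12\,\bar\mu(g)\,.
$$
Let $\WW$ be the law of two-sided Brownian motion with variance
$\ga^2|t|$ and mean $-\ga^2|t|/4$. As above, the law of $B$ given $Z$ is
absolutely continuous with respect to $\WW$. Integrating \eqref{SD}
along the flows, we see that its density times $A^{1/2}$ is invariant
under these shifts, where
$$
A=\int e^{B_t}\,d\hat\mu\,.
$$
The shifts act ergodically. Hence \emph{the law of $B$ given $Z$ is
proportional to $A^{-1/2}\,\WW$}, and it is equivalent to $\WW$.

\subsection{}

Let $\mu^0$ be the multiplicative chaos of $\sqrt{8/3}\,X/\ga$. It
changes by a smooth positive factor under all M\"obius maps
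simultaneously \cite{SW}. For $\ga^2=8/3$ we have $\mu^0=\cM$, and the
factor is constant because $\frac54\ga^2=2+\frac12\ga^2$. In that case
we normalize $e^{-B_t}\mu^0$ to be the chaos of the field minus its
circle averages. It is then a translation covariant function of $Z$.

Put
$$
A_s=\int_{t>s}e^{B_t-B_s}\,d\hat\mu\,,\qquad
A^0_s=e^{-B_s}\mu^0(t>s)\,.
$$
By the Besicovitch differentiation theorem, the ratio of $\mu^0$ to
$\bar\mu$ on small discs around $x_4$ has a finite limit. By (iii) the
same is true at $x_1$, that is,
\begin{equation}\label{bes}
A_s/A_s^0\to R_+\in(0,\infty]\,,\qquad s\to+\infty\,.
\end{equation}
There is a similar limit $R_-$ at the other end.

If $\ga^2=8/3$, then under $\cG_\ga$ the variables $\log A^0_s$ are
tight as $s\to+\infty$. If $\ga^2>8/3$, the scaling of the chaos and its
negative moments give
$$
\liminf\frac1s\log A_s^0\ge\frac{\ga^2}4+\ga\sqrt{\frac83}-\frac{10}3>0\,,
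$$
so that $A_s\to\infty$. In either case, \emph{there is no event of
positive probability on which $A_s\to0$ in probability.}

\subsection{}

\begin{Lemma}\label{Lsel}
There is no translation covariant rule which, with positive
probability, assigns to $Z$ a nonempty bounded set of values of $t$.
\end{Lemma}

\begin{proof}
Suppose there is one. Enlarge the set covariantly to a bounded interval
$I$ with $\hat\mu(I)>0$. By (iii),
$$
\E\,\frac{\mathbf 1(x_2\in I)}{\bar\mu(I)}
=\E\,\frac{\mathbf 1(x_4\in I)}{\bar\mu(I)}\in(0,1]\,.
$$
Put $A_I=\int_Ie^{B_t}d\hat\mu$, so that $\bar\mu(I)=A_I/A$. For a set
of $Z$ of positive probability we obtain $\WW[A^{1/2}/A_I]<\infty$.

Now $e^{B_t/2}$ is a $\WW$-martingale for $t\ge0$. Let
$s>s_0>\max(0,\sup I)$. By independence of increments,
$$
\WW\big[(e^{B_s}A_s)^{1/2}/A_I\big]
=\WW\big[e^{B_{s_0}/2}/A_I\big]\;\WW\big[A_s^{1/2}\big]\,.
$$
The left side tends to zero by dominated convergence. Hence $A_s\to0$
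in probability for these $Z$, which is a contradiction.
\end{proof}

\subsection{}

Suppose that $\ga^2>8/3$. Let $\rho(s)$ be the $\WW$-median of $A_s$
plus that of its analogue for $t<s$. This function is determined by $Z$
up to a factor. It is bounded away from zero and tends to infinity at
both ends. The set $\{\rho\le2\inf\rho\}$ contradicts Lemma \ref{Lsel}.
So $V\ge6/25$ almost surely, and (i) gives
$$
V=\frac6{25}\,,\qquad\ga^2=\frac83\,.
$$

By the zero-one law for $\WW$, the limits $R_\pm$ are functions of $Z$,
with the same normalizing factor as $\hat\mu$. If both were infinite,
the medians of the ratios \eqref{bes} would give the same contradiction.
Suppose, for instance, that $R_+<\infty$, and put
$$
\rho(s)=\WW\Big[\min\Big(1,\Big|\log\frac{A_s}{R_+A^0_s}\Big|\Big)\Big]\,.
$$
Then $\rho(s)\to0$ as $s\to+\infty$. If $\rho$ were not identically
zero, the supremum of $\{\rho>\frac12\sup\rho\}$ would contradict Lemma
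\ref{Lsel}.

Thus $\bar\mu$ and $\cM/|\cM|$ agree on all discs centered at $x_1$. By
(iii), they agree on all discs centered at $\bar\mu$-almost any point.
Differentiation gives $\cM/|\cM|\ge\bar\mu$. Both have mass one, so they
are equal.

By \eqref{SD}, the density of $X$ with respect to $\cG_\ga$, multiplied
by $|\cM|^{1/2}$, is now invariant under all smooth shifts. So it is
constant. Together with the law of $|\mu|$ found in (ii), this
identifies every subsequential limit. We have proved:

\begin{Theorem}
Let $f$ be the random genus zero covering of Section \ref{model}, whose
branch points are independent with a common law of bounded logarithmic
potential. As $N\to\infty$, the measure
$$
\mu=\frac1N\sum_{f(x)=\infty}\delta_x
$$
converges in law, in the weak topology, to the Liouville measure with
$\ga=\sqrt{8/3}$ and insertions of weight $\ga$ at $0$, $1$, $\infty$.
\end{Theorem}

\subsection{}

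In particular, for every $n\ge4$, the poles $x_1,\dots,x_n$ define a
random point of the moduli space $M_{0,n}$, and its law converges. By
Girsanov's theorem, the density of the limit is proportional to the
correlation function
$$
\big\langle V_\ga(0)\,V_\ga(1)\,V_\ga(\infty)\,
V_\ga(x_4)\cdots V_\ga(x_n)\big\rangle\,,\qquad\ga=\sqrt{8/3}\,,
$$
of Liouville conformal field theory, as defined in \cite{DKRV}.

\end{document}
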